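\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand\pd{\partial}
\newcommand\R{\mathbb{R}}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\fb{\mathfrak b}
\newcommand\dv{\operatorname{div}}
\newcommand\step[1]{\smallskip\underline{Step #1.}}

\begin{document}

\title[Non-solvability of the Prandtl equations]
{Non-solvability of the Prandtl equations in three space variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

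\begin{abstract}
The unsteady three dimensional Prandtl equations are shown to be non-solvable in the sense of Lewy. For a generic smooth outer flow, there is no solution of class $C^{40}$ near a point of the wall where the skin friction turns towards low pressure, however the initial and boundary data are chosen. Such turning is forced in a layer started from rest beneath curved streamlines. As a consequence, for a generic smooth potential outer flow, the start-up problem has no solution on any time interval. The obstruction is a neutral mode attached to the wall, whose amplitude obeys a Mizohata equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At high Reynolds number, a viscous fluid adjusts to the no-slip condition inside a thin layer along the wall. Prandtl's theory takes the inviscid outer flow as given, and determines from it the flow in the layer. The first thing to ask of this theory is that a smooth outer flow should have a boundary layer, at least for a short time.

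Let $x\in\R^2$ and $z\ge0$ be the tangential and normal variables, and let $\nabla$ and $\dv$ act in $x$. The tangential velocity $u\in\R^2$ and the normal velocity $w$ satisfy
\begin{equation}\label{P}
\begin{cases}
\pd_tu+u\cdot\nabla u+w\pd_zu+\nabla p=\pd_z^2u,\\
\dv u+\pd_zw=0,\\
(u,w)|_{z=0}=0.
\end{cases}
\end{equation}
As $z\to+\infty$, $u$ is matched to the outer velocity $U(t,x)$, which is related to the given pressure $p(t,x)$ by $\pd_tU+U\cdot\nabla U+\nabla p=0$.

In two space dimensions, Oleinik obtained solutions of finite smoothness for monotone data, and also for layers started from rest \cite{Ole68,OS}. The three dimensional problem is one of the open questions in \cite{OS}. Liu, Wang and Yang \cite{LWY1} solved it for flows without secondary flow, $u=u_1\,(1,\ell(x))$, under the conditions
\begin{equation}\label{H}
\pd_1\ell+\ell\,\pd_2\ell=0,\qquad \pd_2p-\ell\,\pd_1p=0.
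\end{equation}
Later they proved that secondary flow makes the linearized Cauchy problem ill-posed in Sobolev spaces \cite{LWY2}. Ill-posedness of this kind does not say that an outer flow has no boundary layer. The natural initial data, such as the state of rest, might still give a solution. Failing that, one might choose other data or pose the problem differently, as one does for the Cauchy--Riemann equations.

The purpose of this paper is to show that these remedies fail, because the obstruction lies in the outer flow itself. Write $a\times b=a_1b_2-a_2b_1$, and set
\begin{equation}\label{b}
\tau=\pd_zu|_{z=0},\qquad \fb=(\tau\times\pd_t\tau)\,(\tau\times\nabla p).
\end{equation}
The inequality $\fb<0$ says that the skin friction $\tau$ is turning towards the side of lower pressure. By a \emph{local solution} at $(t_0,x_0)$ we mean a solution of \eqref{P} with $u\in C^{40}$ in some neighborhood of $(t_0,x_0,0)$ in $\{z\ge0\}$. No initial, lateral or matching condition is imposed on it.

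\begin{theorem}[Main Result]\label{main}
(1) There is a residual, hence dense, set $\cG\subset C^\infty(\R_t\times\R^2_x)$ such that for $p\in\cG$, the equations \eqref{P} have no local solution with $\fb<0$ at any point of the wall.

(2) Let $p=p_0(t,x)+\epsilon|x|^\sigma$, where $p_0\in C^\infty$, $\epsilon\ne0$, and $\sigma>40$ is not an integer. Then for every $t_0$, there is no local solution at $(t_0,0)$ with $\fb(t_0,0)<0$.
\end{theorem}

In the classical start-up problem, the sign of $\fb$ is not at our disposal. For an integer $m\ge0$ and $\varphi\in C^\infty(\R^2)$, consider
\begin{equation}\label{start}
U=t^m\nabla\varphi,\qquad p=-mt^{m-1}\varphi-\tfrac12t^{2m}|\nabla\varphi|^2,\qquad u|_{t=0}=U|_{t=0}\ \ \text{for }z>0.
\end{equation}
This is the impulsive start if $m=0$, and a gradual acceleration from rest if $m\ge1$. Let $\omega\subset\R^2$ be open and non-empty. A solution of \eqref{P} in $(0,T)\times\omega\times[0,\infty)$ is called \emph{bounded} if it is of class $C^{40}$ there, is bounded together with its $x$-derivatives up to order $m+2$, and attains its initial data pointwise for $z>0$.

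\begin{theorem}\label{rest}
For every $m\ge0$ there is a residual set of $\varphi\in C^\infty(\R^2)$ for which the problem \eqref{P}, \eqref{start} has no bounded solution, for any $T>0$ and any $\omega$.
\end{theorem}

We shall see that $\fb<0$ is forced at every point where the streamlines of $U$ are curved, that is, where the Burgers equation in \eqref{H} fails. The second condition in \eqref{H} plays a similar role. This is the last of the following consequences of Theorem \ref{main}.

\begin{corollary}\label{cor}
Let $p\in\cG$.
\begin{enumerate}
\item[(1)] Identify $\R^2$ with $\mathbb C$, and consider the Stokes layer $u_S=e^{it}(1-e^{-\sqrt i\,z})$, with $\nabla p_S=-ie^{it}$. No local solution is close to $u_S$ in $C^2$, on however small a neighborhood of a wall point.
\item[(2)] At a non-degenerate critical point of $p(t,\cdot)$, every local solution satisfies $\tau\times\pd_t\tau=0$.
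\item[(3)] Let $u|_{t=0}=f(x,z)(1,\ell(x))$ be smooth with bounded derivatives, with $f(x,0)=0$ and $\pd_zf(x,0)>0$. If $\pd_2p-\ell\,\pd_1p\neq0$ at some point of $\{0\}\times\omega$, there is no bounded solution (with $m=0$ in the definition) for any $T>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (2) shows that near an extremum of the pressure, the sign $\fb<0$ can be avoided only through an additional identity. We do not decide whether \eqref{P} is locally solvable where $\fb>0$, and the number $40$ has not been optimized. There is no conflict with the analytic and Gevrey existence theorems, since the pressures to which they apply form a meagre set.
\end{remark}

The mechanism is as follows. If $\eta\cdot\tau=0$, the profile $\eta\cdot u$ has a critical point on the wall. At tangential frequency $k\eta$, the linearized equations then have a neutral mode in a sublayer of thickness $k^{-1/4}$. As $\tau$ turns, the amplitude $A$ of this mode obeys, to leading order,
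\[
\pd_tA-\alpha\gamma\,k^{3/4}\,t\,A=\text{forcing by }p,\qquad \operatorname{Re}\gamma>0,
\]
where $\alpha>0$ if $\fb<0$. This is Mizohata's equation, with the sign for which it is hypoelliptic and not solvable. We use both properties. Hypoellipticity shows that every local solution is almost as regular in $x$ as $p$, which makes the nonlinear terms negligible. Non-solvability then forces $p$ to have more regularity than was assumed.

In Section 2, we state this obstruction precisely and deduce the results above from it. Section 3 contains a subelliptic estimate for the linearized problem, which is used in Section 4 to prove the tangential regularity. In Section 5, we construct approximate solutions to the adjoint problem and establish the obstruction.

We close the introduction with some related works. For the monotone theory in two dimensions, see \cite{XZ,AWXY,MW,JLY}. Without monotonicity, solutions exist for analytic data \cite{SC}, and for data of Gevrey class 2 in two and three dimensions \cite{DG,LMY}. Steady three dimensional flows are studied in \cite{SWY}. The instability at a critical point of the profile was found formally in \cite{CHT}, and rigorously by G\'erard-Varet and Dormy \cite{GD}. It leads to non-existence for linearized Cauchy problems \cite{GN,DK2}, and to failure of Lipschitz dependence for the nonlinear one \cite{GuoN}. These results concern specially chosen initial data. We are not aware of an earlier non-existence theorem for \eqref{P} that holds for the state of rest, or independently of the data.

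Several of our tools are borrowed. Non-solvability was discovered by Lewy \cite{Lewy}. Testing against approximate solutions of the adjoint equation is H\"ormander's method \cite{Hor}, and the model operator is from \cite{Miz}. The auxiliary unknown of Section 4 is a version of those in \cite{DG,LMY}. The third order equation in Lemma \ref{kernel} is the one studied in \cite{GD}, and its relation to the harmonic oscillator was found by De Anna and Kortum \cite{DK1}. We also use wave packets \cite{CF} and the idea of paralinearization \cite{Bony}.

\section{Non-existence of classical solutions}

\subsection{Assumption and the obstruction}

Denote $Q_r=\{|t|<r,\ |x|<r,\ 0\le z<r\}$. After a translation, any local solution with $\fb<0$ satisfies the following for some integer $M\ge1$.

\begin{assumption}\label{ass}
The pair $(u,w)$ solves \eqref{P} in $Q_{1/M}$, with $\|u\|_{C^{40}(Q_{1/M})}\le M$ and $\fb(0,0)\le-1/M$.
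\end{assumption}

Note that $\pd_z^2u|_{z=0}=\nabla p$. Define $\eta\in\R^2$ and $\alpha\in\R$ by
\begin{equation}\label{eta}
\eta\cdot\tau(0,0)=0,\qquad \eta\cdot\nabla p(0,0)=2,\qquad \alpha=-\eta\cdot\pd_t\tau(0,0).
\end{equation}
At the origin $\fb=-2\alpha|\tau|^2/|\eta|^2$. Hence $|\tau(0,0)|$, $|\eta|$ and $\alpha$ lie between positive constants depending only on $M$. Fix $\zeta\in C_c^\infty(\R^2)$ with $\zeta(0)=1$. Let $\gamma$ be the absolute constant defined in \eqref{gamma} below, which has $\operatorname{Re}\gamma>0$. The Schwartz space is denoted by $\cS$.

\begin{prop}\label{obs}
Let Assumption \ref{ass} hold, and let $\|p\|_{C^n}\le M'$ on $\{|t|,|x|<1/M\}$ for some $n\ge40$. For all large $k$ there is a function
\[
\psi_k(t,x)=e^{-ik\eta\cdot x}E_k(k^{3/8}t,k^{1/2}x),\quad E_k(T,X)=e^{-\alpha\gamma T^2/2}\zeta(X)+O(k^{-1/8})\ \text{ in }\cS(\R^3),
\]
supported in $\{|t|,|x|<1/M\}$, such that
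\begin{equation}\label{obs1}
\Big|\int p\,\psi_k\,dt\,dx\Big|\le Ck^{-n-4}.
\end{equation}
All constants, and the threshold for $k$, depend only on $M$, $M'$ and $n$.
\end{prop}

The proof occupies Sections 3--5. We take the proposition for granted in the rest of this section. For a fixed smooth function $\theta(t,x)$ and $\Theta\in\cS(\R^2)$, integration by parts in $x$ and a change of variables give, respectively,
\begin{gather}
\int\theta\,\psi_k=O(k^{-\infty}),\label{test0}\\
\int\theta(t,x)\Theta(kx)\,\psi_k=k^{-19/8}\Big(\theta(0,0)\,\widehat\Theta(\eta)\sqrt{\tfrac{2\pi}{\alpha\gamma}}+o(1)\Big).\label{test1}
\end{gather}
Both are uniform with respect to the solution. From now on $\Theta(x)=e^{-|x|^2}$, so that $\widehat\Theta>0$.

\subsection{Generic outer flows}

\begin{proof}[\bf Proof of Theorem \ref{main}]
(1) For $M\in\mathbb N$ and $x_0\in\mathbb Q^2$, let $\mathcal E$ be the set of smooth $p$ for which some solution satisfies Assumption \ref{ass} around a point $(t_0,x_0)$ with $|t_0|\le M$. Since $\fb<0$ is an open condition, it suffices to show that each of these countably many sets is nowhere dense. We may take $x_0=0$.

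Suppose that $\mathcal E$ is dense in a neighborhood of $p_0$. This neighborhood contains a ball around $p_0$ for the $C^n(K)$ seminorm, with some $n\ge40$ and a compact set $K\supset\{|t|,|x|\le M+1\}$. For large $k$, the function
\[
p_k=p_0+k^{-n-1}\Theta(kx)
\]
lies in the ball. Choose $p\in\mathcal E$ with $\|p-p_k\|_{C^n(K)}\le k^{-n-5}$, and apply Proposition \ref{obs} to a corresponding solution. The constants do not depend on $k$. By \eqref{test0} and \eqref{test1}, we have $|\int p\,\psi_k|\ge ck^{-n-27/8}$. This contradicts \eqref{obs1} for large $k$.

(2) Suppose that there is such a solution, and apply Proposition \ref{obs} with $n=\lfloor\sigma\rfloor$. Away from the origin, the Fourier transform of $|x|^\sigma$ is $c_\sigma|\xi|^{-\sigma-2}$ with $c_\sigma\ne0$. Therefore
\[
\int|x|^\sigma\psi_k=k^{-\sigma-19/8}\Big(c_\sigma|\eta|^{-\sigma-2}\sqrt{\tfrac{2\pi}{\alpha\gamma}}+o(1)\Big).
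\]
Since $\sigma+19/8<n+4$, this and \eqref{test0} contradict \eqref{obs1}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor} (1) and (2)]
For the Stokes layer, $\tau=e^{i(t+\pi/4)}$ and $\fb=-1/\sqrt2$. As $\fb$ depends continuously on the derivatives of $u$ up to order two at the wall, (1) follows. If $\tau\times\pd_t\tau\ne0$ at a non-degenerate critical point of $p(t,\cdot)$, then $\tau\times\nabla p$ vanishes there with non-zero $x$-differential. Thus $\fb$ takes both signs nearby, which proves (2).
\end{proof}

\subsection{Layers started from rest}

Let $\cD[f]$ be the Duhamel solution of $(\pd_t-\pd_z^2)v=f$ in $z>0$, with zero initial and Dirichlet data. Put $\rho=z+\sqrt t$. If $|f_0|\le\rho^j$ and $|f_1|\le z\rho^j$ with $j\ge0$, the Gaussian bounds for the heat kernel give
\begin{equation}\label{heat}
|\cD[f_0+\pd_zf_1]|\le C\rho^{j+2},\qquad |\pd_z\cD[f_0+\pd_zf_1](t,0)|\le Ct^{(j+1)/2}.
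\end{equation}
Moreover, $\pd_z\cD[t^j](t,0)=c(j)t^{j+1/2}$, where $c(j)=\Gamma(j+1)/\Gamma(j+\frac32)$ is strictly decreasing in $j$.

\begin{lemma}\label{sign}
Let $V=\nabla\varphi$ and $V^*=V\cdot\nabla V$, and suppose $V\times V^*\ne0$ at $x_0\in\omega$. For every bounded solution of \eqref{P}, \eqref{start}, there are arbitrarily small $t>0$ such that $\fb<0$ and $\tau\times V\ne0$ at $(t,x_0)$.
\end{lemma}

\begin{proof}[\bf Proof]
We may assume that $T\le1$ and that $\omega$ is bounded. Let $g(t,z)$ be the bounded solution of $g_t-g_{zz}=mt^{m-1}$ with $g|_{z=0}=0$ and $g|_{t=0}=t^m|_{t=0}$. Then $0\le g\le t^m$, and $g_z(t,0)=c_1t^{m-1/2}$ with $c_1=\Gamma(m+1)/\Gamma(m+\frac12)$. Since $-\nabla p=mt^{m-1}V+t^{2m}V^*$, we have
\begin{equation}\label{duh}
u-gV=\cD\big[t^{2m}V^*-\dv(u\otimes u)-\pd_z(wu)\big],\qquad w=-\int_0^z\dv u .
\end{equation}
Suppose that $u=O(\rho^j)$, $0\le j\le2m$, together with a certain number of its $x$-derivatives. By \eqref{heat}, $u-gV=O(\rho^{2j+2})$ with one derivative less. Starting from $j=0$, we reach $u=O(\rho^{2m})$ in at most $m$ steps. One more step gives $u-gV=O(\rho^{4m+2})$, with one $x$-derivative.

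Replacing $u$ by $gV$ on the right of \eqref{duh} therefore changes $\tau$ by $O(t^{3m+3/2})$. The nonlinear term of $gV$ is $g^2V^*$ plus a scalar multiple of $V$. By self-similarity,
\[
\tau=c_1t^{m-1/2}V+t^{2m+1/2}(c_2V^*+c_3(x)V)+O(t^{3m+3/2}),
\]
where $c_2t^{2m+1/2}=\pd_z\cD[t^{2m}-g^2](t,0)$. Thus $0<c_2\le c(2m)$. For $m\ge1$ we have $c_1=m\,c(m-1)$, so $c_1>mc_2$ for all $m\ge0$. As $t\to0$, at $x_0$,
\[
V\times\tau\sim c_2t^{2m+1/2}\,V\times V^*,\qquad \tau\times\nabla p\sim-(c_1-mc_2)t^{3m-1/2}\,V\times V^*.
\]
The angle $\vartheta(t)$ from $V$ to $\tau$ tends to zero and has the sign of $V\times V^*$. Hence $\tau\times\pd_t\tau=|\tau|^2\vartheta'$ has this sign at arbitrarily small times, and at these times $\fb<0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{rest}]
For each $x_0\in\mathbb Q^2$, the condition $(V\times V^*)(x_0)\ne0$ defines an open dense set of $\varphi$. Let $\mathcal E'$ be the set of $\varphi$ for which some solution satisfies Assumption \ref{ass} around a point $(t_0,x_0)$, with $2/M\le t_0\le M$ and $|\tau\times\nabla\varphi|\ge1/M$ at that point. By Lemma \ref{sign}, it suffices to show that each $\mathcal E'$ is nowhere dense. Take $x_0=0$.

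Suppose that $\mathcal E'$ is dense in a ball around $\varphi_0$ for a $C^{n+1}(K)$ seminorm, with $n\ge40$ and $K$ large. Choose $\varphi\in\mathcal E'$ within distance $k^{-n-6}$ of $\varphi_0+k^{-n-2}\Theta(kx)$. Let $p$ and $p_0$ be the pressures \eqref{start} of $\varphi$ and $\varphi_0$. Then $p$ is bounded in $C^n$, and
\[
p=p_0-k^{-n-1}t^{2m}\nabla\varphi_0(x)\cdot(\nabla\Theta)(kx)+O\big(k^{-n-2}e^{-k^2|x|^2/2}\big)+O(k^{-n-6}).
\]
Since $\eta\perp\tau$, the quantity $|\eta\cdot\nabla\varphi_0(0)|$ is bounded below for large $k$. So \eqref{test0} and \eqref{test1} give $|\int p\,\psi_k|\ge ck^{-n-27/8}$, contrary to \eqref{obs1}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor} (3)]
Let $u^0=u|_{t=0}$ and $\tau^0=\pd_zu^0|_{z=0}$. A bounded solution satisfies
\[
u-u^0=\cD[\pd_z^2u^0-\nabla p-\dv(u\otimes u)-\pd_z(wu)].
\]
By \eqref{heat}, $u$ and $\nabla u$ are $O(\rho)$. A second application gives
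\[
\tau=\tau^0+c(0)\sqrt t\,\big(\pd_z^2u^0(x,0)-\nabla p(0,x)\big)+O(t).
\]
Here $\pd_z^2u^0$ is parallel to $\tau^0$, and $\tau^0\times\nabla p(0,x)\ne0$ at the given point. So the angle from $\tau^0$ to $\tau$ tends to zero and has the sign of $-\tau^0\times\nabla p$. As in Lemma \ref{sign}, $\fb<0$ at some small times. This is impossible for $p\in\cG$.
\end{proof}

\section{A subelliptic estimate for the linearized problem}

Throughout, $\|\cdot\|$ is the $L^2$ norm in all the variables present.

\subsection{The model problem}

For a real polynomial $F(z)=c+az+\beta z^2$ and $W=(G,D)$, define
\[
\cA_FW=\big(iFG-G''-D,\ \ iFD-D''-2iF''G\big).
\]
We consider $\cA_F$ on the line, or on the half-line $z>0$ with the conditions
\begin{equation}\label{bc}
G'(0)=0,\qquad D(0)=0.
\end{equation}
On the half-line, $\cA_{z^2}$ is symmetric for the bilinear form
\[
[W,\tilde W]=\int_0^\infty(4iG\tilde G+D\tilde D)\,dz .
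\]

Let $Y$ be the decaying solution of $Y''=s^2Y$ with $Y(0)=1$, which is a multiple of $\sqrt sK_{1/4}(s^2/2)$. It is positive for $s\ge0$, has $Y'(0)<0$, and has Gaussian decay in the sector $|\arg s|\le\pi/8$. Set
\[
y(z)=Y(e^{i\pi/8}z),\qquad W_0=(G_0,D_0)=(y',-2izy).
\]
Then $y''=iz^2y$, so $\cA_{z^2}W_0=0$ and \eqref{bc} holds. Since $4iG_0^2+D_0^2=4i(yy')'$, we have $[W_0,W_0]=-4iy'(0)\ne0$ and $[zW_0,W_0]=2i$. Thus
\begin{equation}\label{gamma}
\gamma:=i\,\frac{[zW_0,W_0]}{[W_0,W_0]}=\frac{e^{3\pi i/8}}{2|Y'(0)|},\qquad \operatorname{Re}\gamma>0.
\end{equation}
Rotating the contour also gives
\begin{equation}\label{mean}
\int_0^\infty D_0\,dz=-2ie^{-i\pi/4}\int_0^\infty sY(s)\,ds\ne0.
\end{equation}

The next lemma shows that there is no other neutral mode.

\begin{lemma}\label{kernel}
Let $\beta\ne0$, and let $W\in H^1$ solve $\cA_FW=0$, either on the line or on the half-line with \eqref{bc}. Then $W=0$, unless the domain is the half-line and $a=c=0$. If $F=z^2$ on the half-line, $W$ is a multiple of $W_0$.
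\end{lemma}

\begin{proof}[\bf Proof]
For $\mu^2=2iF''$, the functions $D\pm\mu G$ solve the parabolic cylinder equations $v''=(iF\mp\mu)v$. At each infinite end, a solution of such an equation either grows or decays like a Gaussian. Hence $W$ and its derivatives decay rapidly.

Put $H=\int_0^zG$, $P=iFH-H''$ and $Q=P'''$. The equations give $P'=iF'H+D$ and
\begin{equation}\label{third}
Q=i(FD+F'G')=i(FP'-F'P).
\end{equation}
In particular, $Q$ is entire and decays rapidly. Differentiating the last expression twice, we find
\[
FQ''-F'Q'+F''Q=iF^2Q .
\]
So $J=\operatorname{Im}(Q'\overline Q)$ satisfies $FJ'-F'J=F^2|Q|^2$. It follows that
\begin{equation}\label{J}
J(z)=-F(z)\int_z^\infty|Q|^2
\end{equation}
for large $z$, and then for all real $z$ by analyticity.

On the line, letting $z\to-\infty$ in \eqref{J} gives $Q=0$. On the half-line, \eqref{bc} gives $P(0)=P'(0)=0$. Hence $Q(0)=0$, and so $J(0)=J'(0)=0$. If $(a,c)\ne(0,0)$, then \eqref{J} again yields $Q=0$. In both cases $P=\lambda F$ for a constant $\lambda$, by \eqref{third}. On the half-line $\lambda=0$, because $P(0)=P'(0)=0$. Now $\tilde H=H+i\lambda$ is a bounded, hence decaying, solution of $\tilde H''=iF\tilde H$, and $\tilde H(0)=0$ in the case of the half-line. Multiplying by $\overline{\tilde H}$, integrating and taking the real part, we get $G=\tilde H'=0$. Thus $W=0$.

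Finally, let $F=z^2$ on the half-line. Both $P$ and $z^2$ solve $P'''=i(FP'-F'P)$, so $P=\lambda z^2$ with $\lambda=P''(0)/2$. Then $\tilde H=H+i\lambda$ is a multiple of $y$, and $W$ is a multiple of $W_0$.
\end{proof}

\begin{lemma}\label{frozen}
Let $|\beta|\le C_1$, and let $W\in H^2$ have compact support and satisfy \eqref{bc} in the case of the half-line. Then $\|W\|\le C\|\cA_FW\|$ in each of the following cases:
\begin{enumerate}
\item[(1)] $|F'|\ge N_1$ on the support of $W$, for a large constant $N_1=N_1(C_1)$;
\item[(2)] the domain is the line, and $|\beta|\ge1/C_1$;
\item[(3)] the domain is the half-line, $|\beta|\ge1/C_1$, and $|a|\ge\epsilon>0$.
\end{enumerate}
Here $C$ depends only on $C_1$, and on $\epsilon$ in case (3). On the half-line with $\beta=1$, we have for all $a$ and $c$,
\begin{equation}\label{rank1}
\|W\|\le C\big(\|\cA_FW\|+|[W,W_0]|\big).
\end{equation}
For the scalar operator $iF-\pd_z^2$ with the Dirichlet condition, the first estimate holds in cases (1)--(3), with no condition on $a$ in (3).
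\end{lemma}

\begin{proof}[\bf Proof]
The real part of the energy identity gives $\|W\|_{H^1}\le C(\|W\|+\|\cA_FW\|)$. Let $I$ be an interval $(j,j+1)$, $j\in\mathbb Z$. By compactness, for every $\delta>0$ there is $C_\delta$ such that
\[
\|v\|_{L^2(I)}\le\delta\|v\|_{H^1(I)}+C_\delta\|qv\|_{H^{-1}(I)}
\]
for all polynomials $q$ of degree at most two with $\sup_I|q|=1$. Take $q=F/\sup_I|F|$, and use
\[
\|FW\|_{H^{-1}(I)}\le C(\|W\|_{H^1(I)}+\|\cA_FW\|_{L^2(I)}).
\]
Summing over the intervals where $\sup_I|F|\ge N$, with $\delta$ small and then $N$ large, we obtain
\begin{equation}\label{E}
\|W\|\le C\big(\|\cA_FW\|+\|W\|_{L^2(E)}\big),
\end{equation}
where $E$ is the union of the intervals with $\sup_I|F|<N$. In case (1), $E$ does not meet the support of $W$.

In the other cases, $E$ consists of a bounded number of intervals. If the estimate fails, there are $F_j$ and $W_j$ with $\|W_j\|=1$ and $\cA_{F_j}W_j\to0$. In the case of \eqref{rank1}, we also have $[W_j,W_0]\to0$. By \eqref{E}, there are unit intervals $I_j$ on which $F_j$ is bounded and $\|W_j\|_{L^2(I_j)}$ is bounded below. We pass to a subsequence.

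If the domain is the line, or if $I_j\to+\infty$, we translate $I_j$ to $(0,1)$. The limit is a non-zero $H^1$ solution of $\cA_FW=0$ on the line, with $F''\ne0$. Otherwise $F_j$ converges without translation, and the limit is a non-zero solution on the half-line satisfying \eqref{bc}. It has $a\ne0$ in case (3), and $[W,W_0]=0$ in the case of \eqref{rank1}. Each alternative contradicts Lemma \ref{kernel}.

The same argument applies to the scalar operator, whose kernel is trivial by the energy identity.
\end{proof}

\subsection{Time dependent shear flows}

Let $0<h,z_0<1$, and let $F(t,z)$ be a real function on $I\times[0,z_0h^{-2}]$, where $I$ is an open interval. Assume that $F(t,0)=0$ and
\begin{equation}\label{Fb}
|F_{zz}|\le C_1,\qquad |F_{zzz}|+|F_{tz}|\le C_1h^2,\qquad |F_{tzz}|\le C_1h^4 .
\end{equation}
Assume also that one of the following holds throughout the domain:
\[
\text{(a)}\ \ |F_z|\ge h^{-2}/C_1;\qquad\qquad\text{(b)}\ \ |F_{zz}|\ge1/C_1\ \text{ and }\ F_{tz}F_{zz}\le-h^2/C_1 .
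\]
Put $\cL=\pd_t+iF-\pd_z^2$, and $\cP W=(\cL G-D,\ \cL D-2iF_{zz}G)$.

\begin{lemma}\label{shear}
There is $C=C(C_1)$ such that the following holds for $h\le h_0(C_1,z_0)$. Let $W$ and $v$ have compact support in $I\times[0,z_0h^{-2})$, be $H^1$ in $t$ and $H^2$ in $z$, and satisfy \eqref{bc} and $v|_{z=0}=0$. Then
\begin{equation}\label{shear1}
h\|W\|+z_0^{-1}h^2\|zW\|\le C\|\cP W\|,\qquad \|v\|\le C\|\cL v\| .
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
Write $a(t)=F_z(t,0)$ and $f=\cP W$.

\step1 Estimates away from the neutral mode.

Take $\chi\in C_c^\infty(-1,1)$, equal to one near $0$, with $\sum_j\chi(s-j)^2=1$. Let $\chi_\nu=\chi(t/R-i)\chi(z/R-j)$, where $\nu=(i,j)$ and $j\ge0$. In each box choose a point $(t_\nu,z_\nu)$ of the domain, with $z_\nu=0$ if $j=0$. On the box, \eqref{Fb} gives
\[
F=F(t,z_\nu)+F_z(t_\nu,z_\nu)(z-z_\nu)+\tfrac12F_{zz}(t_\nu,z_\nu)(z-z_\nu)^2+O(h^2R^3),
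\]
and $F_{zz}=F_{zz}(t_\nu,z_\nu)+O(h^2R)$. Multiplication by $\exp(i\int F(t,z_\nu)dt)$ removes the first term. After a Fourier transform in $t$, we can apply Lemma \ref{frozen} to $\chi_\nu W$, on the half-line if $j=0$ and on the line if $j\ge1$.

We square and sum over $\nu$. The errors contribute at most
\[
C(R^{-1}+h^2R^3)(\|W\|+\|W_z\|),
\]
and $\|W_z\|\le C(\|W\|+\|f\|)$ by the energy identity. So the errors are absorbed if $R$ is large and $h$ is then small. The scalar version of this argument proves the estimate for $v$. For the system it gives
\begin{equation}\label{away}
\|W\|\le C_\epsilon\|\cP W\|
\end{equation}
in case (a), and also in case (b) if $|a(t)|\ge\epsilon$ on the support of $W$. Since $h^2z\le z_0$, \eqref{away} implies \eqref{shear1}.

It remains to consider case (b) when $|a(t_*)|\le1$ for some $t_*$. By complex conjugation and a bounded rescaling of $t$, $z$ and $D$, we may assume $F_{zz}(t_*,0)=2$. Then $a'\le-h^2/C$. Hence the set $I_\epsilon=\{|a|\le2\epsilon\}$, $\epsilon<1$, is an interval within distance $Ch^{-2}$ of $t_*$. For $t\in I_\epsilon$,
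\begin{equation}\label{near}
|F-a(t)z-z^2|\le Ch^2(z^2+z^3),\qquad |F_{zz}-2|\le Ch^2(1+z).
\end{equation}
For $W$ supported in $\{t\in I_\epsilon\}$, we repeat the argument above, using \eqref{rank1} on the boxes with $j=0$. Removing the cut-off $\chi(z/R)$ from the bracket costs $O(R^{-1})\|W\|$. We obtain
\begin{equation}\label{modW0}
\|W\|\le C\big(\|\cP W\|+\|[W,W_0]\|_{L^2_t}\big),
\end{equation}
with $C$ independent of $\epsilon$.

\step2 The amplitude of the neutral mode.

Let $W$ be supported in $\{t\in I_\epsilon\}$, and write
\[
W=A(t)\chi(hz)W_0+W_1,\qquad A=[W,W_0]/[W_0,W_0].
\]
By \eqref{near} and the decay of $W_0$, the $L^2_z$ norm of $\cP(A\chi(hz)W_0)$ is at most $C(|A'|+|aA|+h^2|A|)$. Also $[W_1,W_0]=O(h^2|A|)$. So \eqref{modW0}, applied to $W_1$, gives
\begin{equation}\label{W1}
\|W_1\|\le C\big(\|f\|+\|A'\|+\|aA\|+h^2\|A\|\big).
\end{equation}
Next we pair the equation $\cP W=f$ with $W_0$. Using $[\cA_{z^2}W,W_0]=0$, \eqref{gamma} and \eqref{near}, we get
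\begin{equation}\label{Aeq}
\|A'+\gamma aA\|\le C\big(\|f\|+(\epsilon+h^2)\|W_1\|+h^2\|A\|\big).
\end{equation}
Let $\gamma=\gamma_1+i\gamma_2$ and $\tilde A=A\exp(i\gamma_2\int a\,dt)$. Then
\[
\|A'+\gamma aA\|^2=\|\tilde A'\|^2+\gamma_1^2\|aA\|^2-\gamma_1\int a'|A|^2dt .
\]
Since $\gamma_1>0$ and $a'\le-h^2/C$, it follows that
\begin{equation}\label{miz}
\|A'\|+\|aA\|+h\|A\|\le C\|A'+\gamma aA\|.
\end{equation}
Fix $\epsilon=\epsilon(C_1)$ small. For small $h$, \eqref{W1}--\eqref{miz} yield $\|W_1\|+h\|A\|\le C\|f\|$. As $h^2\|zW\|\le C(h^2\|A\|+z_0\|W_1\|)$, this proves \eqref{shear1} for such $W$.

\step3 The general case.

Split $W$ by a smooth cut-off in $a(t)/\epsilon$ into one part covered by \eqref{away} and one covered by Step 2. The commutator with $\pd_t$ is $O(h^2)\|W\|$. It is absorbed by the term $h\|W\|$ in \eqref{shear1}.
\end{proof}

\subsection{General background states}

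Let Assumption \ref{ass} hold, and set
\[
L=\pd_t+u\cdot\nabla+w\pd_z-\pd_z^2.
\]
For $\Xi=(G,\Lambda)$ with values in $\mathbb C\times\mathbb C^2$, define
\begin{equation}\label{Pk}
\cP_k\Xi=\big(LG-k^{-1/2}\dv\Lambda,\ \ L\Lambda+\Lambda\cdot\nabla u-2k^{1/2}u_{zz}G\big).
\end{equation}
To make sense of this for all $x\in\R^2$, we evaluate the coefficients at $(t,\pi(x),z)$. Here $\pi$ is a smooth map from $\R^2$ into $\{|x|<2r_1\}$, with bounded derivatives, which is the identity on $\{|x|\le r_1\}$.

\begin{prop}\label{sub}
There are positive constants $r_1$, $z_0\le r_1$, $k_0$ and $C$, depending only on $M$, with the following property. Let $k\ge k_0$, and let $\Xi,\Xi_t,\Xi_{zz}\in L^2$, with $G_z=0$ and $\Lambda=0$ at $z=0$. Suppose that $\Xi$ is supported in $\{|t|<r_1,\ z<z_0\}$, and that its Fourier transform in $x$ is supported in $\{k/4\le|\xi|\le4k\}$. Then
\begin{equation}\label{sub1}
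k^{3/8}\|\Xi\|+k^{1/8}\|\Xi_z\|\le C\|\cP_k\Xi\| .
\end{equation}
\end{prop}

\begin{proof}[\bf Proof]
\underline{Step 1.} Coefficients frozen in $x$.

Let $e$ be a unit vector. Either $|e\cdot\tau(0,0)|$ exceeds a small constant, or $e$ is close to $\pm\eta/|\eta|$. By \eqref{eta}, we can fix $r_1$ so that one of the following holds on all of $Q_{2r_1}$:
\begin{itemize}
\item $|e\cdot u_z|$ is bounded below;
\item $e\cdot u_{zz}$ and $e\cdot u_{tz}$ are bounded away from zero and have opposite signs.
\end{itemize}

Fix $x'\in\R^2$ and $k/8\le|\xi|\le8k$. Let $\cP_{x',\xi}$ be obtained from \eqref{Pk} by dropping $w\pd_z$ and $\Lambda\cdot\nabla u$, freezing the coefficients at $x=x'$, and replacing $\nabla$ by $i\xi$. Put $h=k^{-1/8}$, and use $k^{1/2}t$ and $k^{1/4}z$ as new variables. Then $F=k^{-1/2}\xi\cdot u$ satisfies \eqref{Fb} and one of (a), (b), and
\[
f:=k^{-1/2}\cP_{x',\xi}\Xi=\big(\cL G-ik^{-1}\xi\cdot\Lambda,\ \ \cL\Lambda-2u_{zz}G\big),
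\]
where $u_{zz}$ still denotes the derivative in the old variable.

The pair $W=(G,ik^{-1}\xi\cdot\Lambda)$ satisfies $\|\cP W\|\le C\|f\|$. So Lemma \ref{shear} bounds $h\|G\|+z_0^{-1}h^2\|zG\|$ by $C\|f\|$. The scalar estimate and the energy identity give $\|\Lambda\|+\|\Lambda_z\|\le Ch^{-1}\|f\|$. Applying the scalar estimate to $z\Lambda$, we also get
\[
\|z\Lambda\|\le C\big(\|zG\|+\|zf\|+\|\Lambda_z\|\big)\le Cz_0h^{-2}\|f\|
\]
when $h\le z_0$. In the original variables, these bounds read
\begin{equation}\label{fro}
k^{3/8}\|\Xi\|+z_0^{-1}k^{1/2}\|z\Xi\|\le C\|\cP_{x',\xi}\Xi\|\qquad\text{in }L^2_{t,z},
\end{equation}
with $C$ independent of $z_0$.

\step2 Wave packets.

Take $\varpi\in\cS(\R^2)$ with $\|\varpi\|=1$ and $\widehat\varpi$ supported in the unit ball. The transform
\[
(\mathcal Wv)(x',\xi)=\frac{k^{1/2}}{2\pi}\int e^{-i\xi\cdot x}\varpi\big(k^{1/2}(x-x')\big)v(x)\,dx
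\]
is an isometry from $L^2(\R^2)$ into $L^2(\R^4)$, and $\mathcal W\Xi$ is supported in $\{k/8\le|\xi|\le8k\}$. For a Lipschitz function $b$, Plancherel's theorem in $\xi$ gives
\[
\|\mathcal W(bv)-b(x')\mathcal Wv\|\le Ck^{-1/2}\|\nabla b\|_{L^\infty}\|v\|,\qquad \|\mathcal W\nabla v-i\xi\mathcal Wv\|\le Ck^{1/2}\|v\|.
\]
The no-slip condition implies $|u|+|\nabla u|\le Cz$. Therefore
\[
\|\mathcal W\cP_k\Xi-\cP_{x',\xi}\mathcal W\Xi\|\le C\big(k^{1/2}\|z\Xi\|+\|\Xi\|+\|\Xi_z\|\big),
\]
again with $C$ independent of $z_0$. Moreover, the energy identity for $\cP_k$ gives
\[
\|\Xi_z\|\le C\big(k^{1/4}\|\Xi\|+k^{-1/4}\|\cP_k\Xi\|\big).
\]
Apply \eqref{fro} to $\mathcal W\Xi(x',\xi)$, and integrate its square in $(x',\xi)$. The errors are absorbed by taking first $z_0$ small and then $k$ large. This proves \eqref{sub1}.
\end{proof}

\section{Tangential regularity near the wall}

In this section Assumption \ref{ass} holds. For an integer $s\ge2$, consider the following statement:
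\begin{itemize}
\item[$(R_s)$] the $x$-derivatives of $u$ and $u_z$ up to order $s$ are bounded in $L^2(Q_{r_s})$, for some $0<r_s\le1/M$.
\end{itemize}
Constants may depend on $M$, $s$, $r_s$ and this bound. We write
\[
w[v]=-\int_0^z\dv v,\qquad \cN(v)=v_t+v\cdot\nabla v+w[v]v_z-v_{zz},
\]
and $\|v\|_1=\|v\|+\|v_z\|$, with norms taken over $|t|<1$, $x\in\R^2$, $z>0$.

\subsection{Reduction to a local system}

\begin{lemma}\label{red}
Assume $(R_s)$. For every $\kappa\ge1$ there are functions $u^\flat$, $G$ and $\Lambda$ such that in $Q_{r_s/2}$,
\begin{equation}\label{dec}
u=u^\flat+\Lambda+u_z\int_0^zG
\end{equation}
and
\begin{equation}\label{sys}
\begin{cases}
LG-\dv\Lambda=0,\\
L\Lambda+\Lambda\cdot\nabla u-2u_{zz}G=f:=-\nabla p-\cN(u^\flat)+f^\sharp,\\
G_z|_{z=0}=0,\qquad\Lambda|_{z=0}=0 .
\end{cases}
\end{equation}
The functions $u^\flat$ and $\cN(u^\flat)$ are bounded in the norm $\|\cdot\|_1$, and their Fourier transforms in $x$ are supported in $\{|\xi|\le2\kappa\}$. Moreover,
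\begin{equation}\label{redb}
\|(G,\Lambda)\|_1\le C\kappa^{2-s},\qquad\|f^\sharp\|\le C\kappa^{-s-30}.
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
Multiply $u$ by a cut-off supported in $Q_{r_s}$ and equal to one on $Q_{r_s/2}$. In this proof, $u$ denotes the product and $w=w[u]$. Let $u^\flat$ be obtained from $u$ by a smooth Fourier multiplier in $x$, supported in $\{|\xi|\le\kappa\}$ and equal to one for $|\xi|\le\kappa/2$. Put $v=u-u^\flat$. By $(R_s)$ and the $C^{40}$ bound,
\[
\|\nabla^jv\|_1\le C\kappa^{j-s}\quad(j\le2),\qquad \|v\|_{L^\infty}+\|v_z\|_{L^\infty}\le C\kappa^{-39}.
\]
In $Q_{r_s/2}$ we have $\cN(u)=-\nabla p$. Expanding $\cN(u-v)$ there gives
\[
Lv+v\cdot\nabla u+w[v]u_z=f,\qquad\text{with}\quad f^\sharp=v\cdot\nabla v+w[v]v_z .
\]
The bound for $f^\sharp$ follows.

Let $\chi(z)$ be a cut-off equal to one on $[0,1]$, and let $H$ solve the linear transport-diffusion problem
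\[
(L-w_z)H=-\chi(z)w[v],\qquad H|_{z=0}=0,\qquad H|_{t=-1}=0 .
\]
The source vanishes near $t=-1$. One obtains $H$ by adding a vanishing viscosity in $x$. Differentiating in $(t,x)$ and using the equation shows that $H\in H^4$. The energy estimates for $H$ and $\nabla H$ give $\|H\|_1+\|\nabla H\|_1\le C\kappa^{2-s}$.

Set $G=H_z$ and $\Lambda=v-Hu_z$, so that \eqref{dec} holds. On the wall, $\Lambda=0$, and the equation for $H$ gives $G_z=0$. Since $w_{zz}=-\dv u_z$, differentiating that equation in $z$ yields
\[
LG=-\pd_z(\chi w[v])-\dv(Hu_z).
\]
The energy estimate for this equation completes the proof of \eqref{redb}. For $z<1$, its right hand side equals $\dv\Lambda$. Finally, for $z<1$, substitution gives
\[
Lv+v\cdot\nabla u+w[v]u_z=L\Lambda+\Lambda\cdot\nabla u-2u_{zz}G+H\,\pd_z\cN(u).
\]
The last term vanishes in $Q_{r_s/2}$, because $p$ does not depend on $z$.
\end{proof}

\subsection{Gain of regularity}

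\begin{theorem}\label{reg}
Let Assumption \ref{ass} hold, and let $\|p\|_{C^n}\le M'$ with $n\ge4$. Then $(R_{n-2})$ holds, with a radius and a bound depending only on $M$, $M'$ and $n$.
\end{theorem}

\begin{proof}[\bf Proof]
The statement $(R_2)$ is clear. We assume $(R_s)$ with $s\le n-3$, and prove $(R_{s+1})$. For large $k$, apply Lemma \ref{red} with $\kappa=k/16$, and put $\Xi=(G,k^{1/2}\Lambda)$.

Choose cut-offs $\chi_0,\dots,\chi_{41}$, equal to one near the origin and supported in
\[
Q_{r_s/2}\cap Q_{r_1}\cap\{z<z_0\}.
\]
Each is taken to be a function of $(t,x)$ times a non-increasing function of $z$. Choose also $\theta_0,\dots,\theta_{41}\in C_c^\infty(\{\frac14<|\xi|<4\})$ with $\theta_0=1$ on $\{\frac12\le|\xi|\le2\}$. We require that $\chi_{j+1}=1$ near the support of $\chi_j$, and $\theta_{j+1}=1$ near the support of $\theta_j$. Define
\[
\Pi_j=\theta_j(D_x/k)\chi_j,\qquad N_j=k^{1/4}\|\Pi_j\Xi\|+\|\pd_z\Pi_j\Xi\| .
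\]

On the support of $\chi_j$, \eqref{sys} says that $\cP_k\Xi=(0,k^{1/2}f)$. We have $\|\Pi_j\nabla p\|\le Ck^{1-n}$, and $\|\Pi_j\cN(u^\flat)\|=O(k^{-\infty})$ because the frequencies are separated. Hence
\[
\|\Pi_j\cP_k\Xi\|\le Ck^{-s-3/2}.
\]

To estimate the commutator, write $\Xi=\Pi_{j+1}\Xi+(1-\Pi_{j+1})\Xi$. The commutators of $\Pi_j$ with $\pd_t$, with $u\cdot\nabla$ and with the coupling terms in \eqref{Pk} are bounded on $L^2$, uniformly in $k$. Those with $w\pd_z$ and $\pd_z^2$ involve one $z$-derivative. So the first part contributes at most $CN_{j+1}$. For the second part, we use $\chi_j(1-\chi_{j+1})=0$ and the bound
\begin{equation}\label{sep}
\|\theta_j(D_x/k)\,b\,(1-\theta_{j+1}(D_x/k))\|_{L^2\to L^2}\le Ck^{-37}\|b\|_{C^{37}} .
\end{equation}
They show that this part contributes at most $Ck^{-30}\|\Xi\|_1$.

Proposition \ref{sub}, applied to $\Pi_j\Xi$, now gives
\[
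k^{1/8}N_j\le C\big(k^{-s-3/2}+N_{j+1}\big),\qquad 1\le j\le40 .
\]
By \eqref{redb}, $N_{41}\le Ck^{3-s}$. It follows that $N_1\le Ck^{-s-3/2}$.

Finally, we multiply \eqref{dec} by $\chi_0$ and apply $\theta_0(D_x/k)$. In the resulting expression, $G$ and $\Lambda$ may be replaced by $\chi_1G$ and $\chi_1\Lambda$, and the term $u^\flat$ contributes $O(k^{-\infty})$. Using \eqref{sep} once more, we get
\[
\|\theta_0(D_x/k)(\chi_0u)\|_1\le C\big(N_1+k^{-30}\|\Xi\|_1\big)+O(k^{-\infty})\le Ck^{-s-3/2}.
\]
Summation over dyadic $k$ gives $(R_{s+1})$ on a cylinder where $\chi_0=1$.
\end{proof}

\section{Construction of approximate solutions to the adjoint problem}

In this section we prove Proposition \ref{obs}. By Theorem \ref{reg}, $(R_s)$ holds with $s=n-2$. Let $g$ and $\lambda$ be scalar and vector test functions supported in $Q_{r_s/2}$, with $g_z=0$ and $\lambda=0$ at $z=0$. Multiplying \eqref{sys} by $(g,\lambda)$ and integrating by parts, we obtain
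\begin{equation}\label{dual}
\int f\cdot\lambda=\int\big(G\,\mathcal R_1+\Lambda\cdot\mathcal R_2\big),
\end{equation}
where
\[
\mathcal R_1=L^tg-2u_{zz}\cdot\lambda,\qquad \mathcal R_2=L^t\lambda+\sum_{j=1}^2\lambda_j\nabla u_j+\nabla g,
\]
and $L^t=-\pd_t-u\cdot\nabla-w\pd_z-\pd_z^2$. We shall choose $(g,\lambda)$ so that $\mathcal R_1$ and $\mathcal R_2$ are $O(k^{-8})$.

\subsection{Construction of the zero-th order approximate solution}

Set $h=k^{-1/8}$ and
\[
t=h^3T,\quad x=h^4X,\quad z=h^2Z,\qquad (g,\lambda)=e^{-ik\eta\cdot x}(h^4\tilde g,\tilde\lambda),\quad \Phi=(\tilde g,\tilde\lambda).
\]
Let $\mathcal X$ be the space of finite sums of products $A(T)B(X)\Psi(Z)$, where $A\in\cS(\R)$, $B\in C_c^\infty(\R^2)$, and $\Psi$ is a Schwartz function on $[0,\infty)$.

Replace $u$ by its Taylor polynomial $u^T$ of degree $39$ at the origin, and $w$ by $w[u^T]$. For $\Phi\in\mathcal X$, we then have on $Q_{1/M}$,
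\begin{equation}\label{exp}
e^{ik\eta\cdot x}(\mathcal R_1,h^4\mathcal R_2)=\sum_{j\ge0}h^j\cT_j\Phi+O(h^{70}).
\end{equation}
The sum is finite, and the $\cT_j$ are differential operators with polynomial coefficients, which preserve $\mathcal X$. By \eqref{eta},
\[
h^{-4}\eta\cdot u^T=Z^2-h\alpha TZ+O(h^2),
\]
and all the other coefficients contribute to the orders $h^0$ and $h^1$ only through $q=\nabla p(0,0)$. With $L_0=iZ^2-\pd_Z^2$, we find
\[
\cT_0\Phi=\big(L_0\tilde g-2q\cdot\tilde\lambda,\ \ L_0\tilde\lambda-i\eta\tilde g\big),\qquad\cT_1=-\pd_T-i\alpha TZ .
\]

The operator $\cA_{Z^2}$ with the conditions \eqref{bc} has compact resolvent, and is symmetric for $[\cdot,\cdot]$. By Lemma \ref{kernel} and the Fredholm alternative, $\cA_{Z^2}W=\tilde W$ is solvable if and only if $[\tilde W,W_0]=0$. If $\tilde W$ is a Schwartz function, so is $W$, by energy estimates with polynomial weights.

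Since $q\cdot\eta=2$, the equation $\cT_0\Phi=(\phi_1,\phi_2)$ implies
\[
\cA_{Z^2}(\tilde g,2q\cdot\tilde\lambda)=(\phi_1,2q\cdot\phi_2).
\]
Conversely, given a solution $(\tilde g,d)$ of this system, we solve the Dirichlet problem $L_0\tilde\lambda=\phi_2+i\eta\tilde g$. Then $2q\cdot\tilde\lambda=d$ by uniqueness. Therefore $\cT_0\Phi=(\phi_1,\phi_2)\in\mathcal X$ has a solution in $\mathcal X$ satisfying the boundary conditions if and only if
\[
\mathcal C(\phi_1,\phi_2):=[(\phi_1,2q\cdot\phi_2),W_0]=0 .
\]
The kernel of $\cT_0$ is spanned by $\Phi_*=(G_0,\frac14\eta D_0)$. By \eqref{gamma}, for any $A(T,X)$,
\begin{equation}\label{amp}
\mathcal C\big(\cT_1(A\Phi_*)\big)=-[W_0,W_0]\,(\pd_T+\alpha\gamma T)A .
\end{equation}
We take
\[
\Phi_0=A_0\Phi_*,\qquad A_0=e^{-\alpha\gamma T^2/2}\zeta(X).
\]
This belongs to $\mathcal X$ because $\alpha\operatorname{Re}\gamma>0$. It satisfies $\cT_0\Phi_0=0$ and $\mathcal C(\cT_1\Phi_0)=0$.

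\subsection{Construction of the higher order approximate solutions}

We solve successively
\begin{equation}\label{rec}
\cT_0\Phi_j=-\sum_{i=1}^{j}\cT_i\Phi_{j-i},\qquad1\le j\le69 .
\end{equation}
For $j=1$, the solvability condition holds by the choice of $A_0$. For $j\ge2$, we are still free to add a term $A_{j-1}\Phi_*$ to $\Phi_{j-1}$. By \eqref{amp}, the solvability condition becomes
\[
(\pd_T+\alpha\gamma T)A_{j-1}=B_j(T,X),
\]
with a known $B_j$ that is a finite sum of products as above. It has the solution
\[
A_{j-1}=\int_0^Te^{-\alpha\gamma(T^2-S^2)/2}B_j(S,X)\,dS,
\]
which is again a Schwartz function of $T$. This defines $\Phi_0,\dots,\Phi_{69}\in\mathcal X$. Their Schwartz seminorms are bounded in terms of $M$, since $\alpha$ lies in a compact subset of $(0,\infty)$.

Take $\Phi=\sum_{j\le69}h^j\Phi_j$, and multiply $(g,\lambda)$ by fixed cut-offs in $t$ and $z$, equal to one near zero. For large $k$, the result is supported in $Q_{r_s/2}$ and satisfies the boundary conditions. The cut-offs produce errors $O(k^{-\infty})$. By \eqref{exp} and \eqref{rec},
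\begin{equation}\label{res}
\|\mathcal R_1\|+\|\mathcal R_2\|\le Ch^{66}\le Ck^{-8}.
\end{equation}

\begin{proof}[\bf Proof of Proposition \ref{obs}]
Apply Lemma \ref{red} with $s=n-2$ and $\kappa=k|\eta|/8$. By \eqref{redb} and \eqref{res}, the right hand side of \eqref{dual} is $O(k^{4-n}k^{-8})$.

On the left hand side, $f^\sharp$ contributes $O(k^{-n-28})$. The Fourier transform of $\lambda$ in $x$ is concentrated at $-k\eta$, on the scale $k^{1/2}$. That of $\cN(u^\flat)$ is supported in $\{|\xi|\le k|\eta|/4\}$. So $\cN(u^\flat)$ contributes $O(k^{-\infty})$, and we are left with
\[
\Big|\int p\,\dv\lambda\;dt\,dx\,dz\Big|\le Ck^{-n-4}.
\]
The pressure does not depend on $z$. By construction,
\[
\int_0^\infty\dv\lambda\,dz=-\frac{i}{4}\,k^{3/4}|\eta|^2\Big(\int_0^\infty D_0\,dZ\Big)\,e^{-ik\eta\cdot x}E_k(T,X),
\]
where $E_k=A_0+O(h)$ in $\cS(\R^3)$. The constant in front is non-zero by \eqref{mean}. Dividing by it gives \eqref{obs1}. This proves the proposition, and with it Theorems \ref{main} and \ref{rest} and Corollary \ref{cor}.
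\end{proof}

\end{document}
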